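\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\NC}{\operatorname{NC}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The number of fundamental invariants]{The Hilbert series and the number of fundamental invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

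\begin{abstract}
Let $G$ be a simple complex algebraic group and $V$ a sum of copies of an irreducible representation with large highest weight. We prove that the Hilbert series determines the number of minimal generators of $\C[V]^G$ in every degree above a constant depending on $G$, up to an error that is negligible compared with the number of invariants of that degree. The same holds for covariants of any fixed weight. In this sense Sylvester's fundamental postulate, though false, is asymptotically true. The proportion of invariants that are indecomposable falls from one to zero in a window of bounded width. For binary forms of degree $d$, the window is at degree $3\log_2 d+\frac32\log_2\log d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:Intro}

Let $V$ be a finite dimensional representation of a connected complex algebraic group $G$ with simple Lie algebra, and let $U$ be a maximal unipotent subgroup. The algebra of covariants $\Cov=\C[V]^U=\bigoplus\Cov_{k,\mu}$ is graded by degree $k$ and dominant weight $\mu$. Its part of weight zero is the algebra of invariants $R=\C[V]^G$. The classical example is that of $\SL_2$ acting on binary forms of degree $d$, where $\mu$ is the order of a covariant. The \emph{Hilbert series}
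\[
\Hilb_\mu(t)=\sum_{k\ge0}h_{k,\mu}\,t^k,\qquad h_{k,\mu}=\dim\Cov_{k,\mu},
\]
are computable by the Molien--Weyl formula \cite{DK}. For $\SL_2$-invariants, there are explicit formulas due to Springer \cite{Springer} when $V$ is irreducible, and to de Carvalho Cayres Pinto, Herbig, Herden, and Seaton \cite{CHHS} in general.

This paper concerns the problem for which Cayley \cite{Cayley} and Sylvester \cite{SF} developed these series. They wanted the number $\nu_{k,\mu}$ of \emph{groundforms}, that is, of elements of degree $k$ and weight $\mu$ in a minimal generating set of $\Cov$. Let $\rho_{k,\mu}$ be the corresponding number of minimal relations. Sylvester's method rested on his \emph{fundamental postulate} that generators and relations never share the same degree and order. Hammond \cite{Hammond} showed that the postulate fails for $d=7$; see also \cite{DL}. Counting generators has since required computation in the algebra itself, which for the invariants of the forms of degree $9$ and $10$ was carried out only in 2010 \cite{BP9,BP10}.

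The Hilbert series does give a lower bound. Let $\Cov_+$ be the ideal of elements of positive degree. The component of $\Sym^2\Cov_+$ of degree $k$ and weight $\mu$ has dimension
\[
s_{k,\mu}=\frac12\sum_{j=1}^{k-1}\ \sum_{\mu'+\mu''=\mu}h_{j,\mu'}\,h_{k-j,\mu''}+\frac12h_{k/2,\mu/2}.
\]
Here and below, $\mu'$ and $\mu''$ are dominant weights of $G$, and the last term is omitted when it is undefined. Multiplication maps $\Sym^2\Cov_+$ onto $\Cov_+^2$, so for $k\ge1$,
\begin{equation}
\label{eq:Trivial}
\nu_{k,\mu}\ge\max(0,\,h_{k,\mu}-s_{k,\mu}).
\end{equation}
By dimension counts, Howe \cite{Howe} showed that for fixed $k$ and $d\to\infty$, almost all invariants of degree $k$ of a binary form are fundamental. Kadish \cite{Kadish} showed for semisimple groups that the total number of generators grows faster than any polynomial as the highest weight is scaled. Related lower bounds appear in Popov's work \cite{Popov}. Upper bounds are harder, since they require showing that products are linearly independent. The degree bounds of Jordan \cite{Jordan} and Derksen \cite{Derksen} give $\nu_{k,\mu}=0$ once $k$ exceeds a polynomial in the highest weight, but say nothing about smaller degrees.

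Our main result, Theorem~\ref{thrm:Main}, states that the inequality \eqref{eq:Trivial} is asymptotically an equality, uniformly in the degree. To state it, we need some notation. Let $V=V_\lambda^{\oplus q}$, where $V_\lambda$ is irreducible with highest weight $\lambda$ and $q\ge1$ is arbitrary. Let $D=\dim V$, and let $d$ be the largest coefficient of $\lambda$ in the basis of fundamental weights. For forms in any number of variables, $d$ is their degree. We assume that $V$ is faithful, which is harmless because $G$ has only finitely many central quotients. Let $n=\dim G$, and let $K$ be a maximal compact subgroup with a fixed bi-invariant Riemannian metric and Lie algebra $\mathfrak k$. Define $\sigma>0$ by $\tr_V(\xi^2)=-D\sigma^2|\xi|^2$ for $\xi\in\mathfrak k$. Finally, set $e_\mu=\dim V_\mu$ and
\begin{equation}
\label{eq:Lambda}
\kappa_\mu=\sum_{\mu'+\mu''=\mu}\frac{e_{\mu'}e_{\mu''}}{e_\mu},
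\qquad
\Lambda_{k,\mu}=\kappa_\mu\,\frac{2^{k+n-1}}{\vol K}\left(\frac{2\pi}{k\sigma^2}\right)^{n/2}.
\end{equation}

\begin{theorem}
\label{thrm:Main}
Fix $G$ and $\mu$. There is a constant $k_0$ such that, as $d\to\infty$,
\[
\nu_{k,\mu}=\max(0,\,h_{k,\mu}-s_{k,\mu})+o(h_{k,\mu})
\]
and
\[
\nu_{k,\mu}=\big(\max(0,\,1-\Lambda_{k,\mu})+o(1)\big)\,h_{k,\mu},
\]
uniformly in $V=V_\lambda^{\oplus q}$ and in $k\ge k_0$.
\end{theorem}

\begin{corollary}
\label{cor:Postulate}
With the same uniformity, $\min(\nu_{k,\mu},\rho_{k,\mu})=o(h_{k,\mu})$. Moreover, if $a<2n$ is fixed and $k_0\le k\le a\log_2d$, then
\[
\rho_{k,\mu}=\max(0,\,s_{k,\mu}-h_{k,\mu})+o(h_{k,\mu}+s_{k,\mu}).
\]
\end{corollary}

Since $\sigma$ has the order of magnitude of $d$, the proportion $\nu_{k,\mu}/h_{k,\mu}$ passes from $1$ to $0$ at
\[
k=n\log_2d+\frac n2\log_2\log d+O(1).
\]
For the invariants of binary forms, $\sigma^2=d(d+2)/3$ when $\operatorname{SU}_2$ is the unit sphere, and
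\[
\Lambda_{k,0}\sim\frac{24\sqrt6}{z\sqrt\pi}\cdot\frac{2^k}{k^{3/2}d^3},
\]
where $z=1$ for even $d$ and $z=2$ for odd $d$. Thus Howe's theorem remains true up to degree about $3\log_2d$, and beyond the window almost every invariant is a sum of products. Note that Theorem~\ref{thrm:Main} is a statement about proportions. It determines neither the last degree of a generator nor the total number of generators. Indeed, for odd $d$ the latter is at least $\exp(c\sqrt d)$ by \cite{DEN,Kac}, so generators do occur far above the window.

The proof realizes the generators as the kernel of a sum of orthogonal projections, one for each way of splitting $k$ tensor factors into two sets. We show that the spectrum of this sum follows the Marchenko--Pastur law \cite{MP} with parameter $\Lambda_{k,\mu}$, whose mass at zero is $\max(0,1-\Lambda_{k,\mu})$. The moment calculation has an abelian precedent in the work of Borgs, Chayes, and Pittel \cite{BCP} on integer partitioning, where the limit is Poisson. Here $K$ contains free groups, and this eliminates the crossing partitions from the moments. The count of splittings also underlies Stroh's theorem on perpetuants \cite{KP}, which concerns covariants of nearly maximal order.

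In Section~\ref{sec:Back}, we fix conventions and estimate the character of $V$. Section~\ref{sec:Hilb} contains the estimates for the coefficients of the Hilbert series. We define the operator and compute its moments in Section~\ref{sec:Moments}. In Section~\ref{sec:Gens}, we treat large degrees and complete the proofs of Theorem~\ref{thrm:Main} and Corollary~\ref{cor:Postulate}.

\section{Background and Definitions}
\label{sec:Back}

Throughout, $d$ is sufficiently large. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on $G$, $\mu$, and other parameters declared to be fixed, but not on $V$ or $k$. All $o(1)$ terms are uniform in the stated ranges. We write $[k]=\{1,\ldots,k\}$, and $dg$ is the Haar probability measure on $K$.

Replacing $V$ by its dual changes neither $d$ nor $\sigma$, so we work with $S=\Sym V$ in place of $\C[V]$. Fix a $K$-invariant Hermitian form on $V$. We identify $S_k$ with the image of the symmetrizer $\Sigma$ on $V^{\otimes k}$, so that $xy=\Sigma(x\otimes y)$. The center $Z$ of $K$ acts faithfully on $V$ by scalars, and we identify it with the group of $z$th roots of unity, where $z=|Z|$. We call $(k,\mu)$ \emph{admissible} if every $\zeta\in Z$ acts on $V_\mu$ by $\zeta^k$. For each $\mu$, the admissible $k$ form one residue class modulo $z$, and $h_{k,\mu}=0$ for all other $k$.

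The Casimir operator acts on $V$ by $n\sigma^2$, so $cd\le\sigma\le Cd$. An element $\xi\in\mathfrak k$ has operator norm at most $Cd|\xi|$ on $V$, and $D>d$. Let $\tau(g)=\tr_V(g)/D$ be the normalized character. Since $\tr_V\xi=0$,
\begin{equation}
\label{eq:Taylor}
\tau(\exp\xi)=1-\tfrac12\sigma^2|\xi|^2+O(d^3|\xi|^3).
\end{equation}
Let $\delta(g)$ be the distance from $g\in K$ to $Z$. The function $\delta$ is subadditive and is invariant under inversion and conjugation.

\begin{lemma}
\label{lem:Character}
For all $g\in K$, we have $|\tau(g)|\le(1+cd^2\delta(g)^2)^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $V=V_\lambda$ and that $g\notin Z$ lies in a fixed maximal torus. The roots embed the quotient of this torus by $Z$ in a product of circles, so some root $\alpha$ satisfies $|\alpha(g)-1|\ge c\delta(g)$. Let $E$ be a root vector for $\alpha$. Then $V_\lambda$ is a direct sum of $\dim V_\lambda^E$ strings in the direction $\alpha$, where $V_\lambda^E$ is the kernel of $E$. The trace of $g$ on each string is a geometric sum of modulus at most $2/|\alpha(g)-1|$.

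To bound the number of strings, consider the integral domain $\bigoplus_\chi V_\chi$ with Cartan multiplication, where $\chi$ runs over the dominant weights of the simply connected cover of $G$. On it, $E$ acts as a derivation. Let $\omega$ be a fundamental weight with coefficient $d$ in $\lambda$. As the Lie algebra is simple, $E$ is a nonzero nilpotent operator on $V_\omega$. Choose $f\in V_\omega$ with $f_0=Ef\ne0$ and $Ef_0=0$. The subspaces $f^af_0^{d-a}V_\lambda^E$ of $V_{\lambda+d\omega}$, for $0\le a\le d$, are independent: apply to a relation the power $E^a$, where $a$ is the largest index occurring in it. By Weyl's dimension formula,
\[
(d+1)\dim V_\lambda^E\le\dim V_{\lambda+d\omega}\le\dim V_{2\lambda}\le2^n\dim V_\lambda.
\]
Therefore $|\tau(g)|\le C_0/x$, where $x=d\delta(g)$ and $C_0$ depends only on $G$.

This proves the lemma if $x\ge2C_0$. If $x<2C_0$, put $a=\lceil2C_0/x\rceil\le4C_0/x$. For large $d$ we have $\delta(g^a)=a\delta(g)$, and hence $|\tau(g^a)|\le1/2$. If $u_1,\ldots,u_D$ are the eigenvalues of $g$, then $1-|\tau(g)|^2=\sum_{i,j}|u_i-u_j|^2/(2D^2)$. It follows that
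\[
\tfrac34\le1-|\tau(g^a)|^2\le a^2\big(1-|\tau(g)|^2\big),
\]
so that $|\tau(g)|^2\le1-cx^2$.
\end{proof}

Define $j_0=8n$ and
\[
\tau_+(g)=\max\big(|\tau(g)|,\,d^{-1/4}\big),
\qquad
p_j=\frac z{\vol K}\left(\frac{2\pi}{j\sigma^2}\right)^{n/2}.
\]
Thus $p_j$ has the order of magnitude of $(d^2j)^{-n/2}$, and $\Lambda_{k,\mu}=\kappa_\mu2^{k+n-1}p_k/z$. For $j\ge j_0$, Lemma~\ref{lem:Character} and Bernoulli's inequality give
\[
\tau_+(g)^j\le\big(1+cjd^2\delta(g)^2\big)^{-j_0/2}+d^{-j/4}.
\]
Integrating, we obtain for all $j\ge j_0$ and $\eta\ge0$ that
\begin{equation}
\label{eq:Tail}
\int_{\delta(g)\ge\eta/(\sigma\sqrt j)}\tau_+(g)^j\,dg\le C\left(\frac1{1+\eta}+\frac1d\right)p_j.
\end{equation}

The next lemma shows that symmetrization has little effect on traces in small degrees. For $a_1,\ldots,a_k\in K$, set
\[
\Phi(a_1,\ldots,a_k)=\frac{k!}{D^k}\tr\big(\Sigma\circ(a_1\otimes\cdots\otimes a_k)\big).
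\]

\begin{lemma}
\label{lem:Sym}
If $k\le(\log d)^7$, then
\[
\Big|\Phi(a_1,\ldots,a_k)-\prod_i\tau(a_i)\Big|\le2k^2d^{-1/2}\prod_i\tau_+(a_i).
\]
In particular, $|\Phi(a_1,\ldots,a_k)|\le2\prod_i\tau_+(a_i)$.
\end{lemma}

\begin{proof}
Write $k!\,\Sigma$ as the sum of all permutations. The identity contributes $\prod_i\tau(a_i)$. A permutation with $k-s$ cycles is a product of $s$ transpositions. Hence there are at most $k^{2s}$ such permutations, and each moves at most $2s$ points. The trace factors over the cycles, so each contributes at most
\[
D^{-s}\prod_{i\text{ fixed}}|\tau(a_i)|\le D^{-s}d^{s/2}\prod_i\tau_+(a_i)\le d^{-s/2}\prod_i\tau_+(a_i).
\]
Now sum over $s\ge1$.
\end{proof}

\section{Estimates for the Hilbert Series}
\label{sec:Hilb}

In this section and the next, $(k,\mu)$ is admissible, $\chi_\mu$ is the character of $V_\mu$, and $\Lambda=\Lambda_{k,\mu}$.

\subsection{Small Degrees}
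\label{subsec:Small}

We use Laplace's method, as Biane \cite{Biane} did for tensor powers of a fixed representation.

\begin{proposition}
\label{prop:Small}
Let $1\le k\le(\log d)^7$. Then $h_{k,\mu}\le Cd^{-1/4}D^k/k!$, and if $k\ge j_0$, then $h_{k,\mu}\le Cp_kD^k/k!$. If both $k$ and $d$ tend to infinity, then
\begin{equation}
\label{eq:hAsymp}
h_{k,\mu}=(1+o(1))\,e_\mu\,p_k\,\frac{D^k}{k!}.
\end{equation}
\end{proposition}

\begin{proof}
We have
\[
h_{k,\mu}=\frac{D^k}{k!}\int_K\overline{\chi_\mu(g)}\,\Phi(g,\ldots,g)\,dg.
\]
As $1/\delta$ is integrable, Lemma~\ref{lem:Character} gives $\int\tau_+\le Cd^{-1/4}$. The two upper bounds now follow from Lemma~\ref{lem:Sym} and \eqref{eq:Tail}. These also allow us to replace $\Phi$ by $\tau^k$ and restrict to $\delta(g)\le\eta/(\sigma\sqrt k)$, changing the integral by at most $(C/\eta+o(1))p_k$. In this region, write $g=\zeta\exp(\xi/(\sigma\sqrt k))$ with $\zeta\in Z$. For fixed $\eta$, the integrand tends uniformly to $e_\mu\exp(-|\xi|^2/2)$ by \eqref{eq:Taylor} and admissibility. Letting $\eta\to\infty$ yields \eqref{eq:hAsymp}.
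\end{proof}

We fix $k_0\ge2j_0$ such that $h_{k,\mu}\ge p_kD^k/(2\,k!)$ for all admissible $k$ with $k_0\le k\le(\log d)^7$ and all large $d$. In particular, $h_{k,\mu}\to\infty$ in this range.

\begin{proposition}
\label{prop:Products}
If $k_0\le k\le(\log d)^7$, then $s_{k,\mu}/h_{k,\mu}=\Lambda+o(1+\Lambda)$. If also $k\ge\log d$, this remains true when only the products with $|j-k/2|\le k^{2/3}$ are retained in $s_{k,\mu}$.
\end{proposition}

\begin{proof}
Consider the ratios $h_{j,\mu'}h_{k-j,\mu''}/h_{k,\mu}$. By Proposition~\ref{prop:Small}, those with $\min(j,k-j)<j_0$ have sum at most $Ck^{j_0}d^{-1/4}=o(1)$. Each of the others is at most
\[
C\binom kj\frac{p_jp_{k-j}}{p_k}\le C\binom kjd^{-n}.
\]
If $k<\log d$, the sum of all the ratios is therefore $o(1)$, and so is $\Lambda$.

Suppose that $k\ge\log d$. By Hoeffding's inequality, the remaining ratios with $|j-k/2|>k^{2/3}$ have sum at most $C2^kd^{-n}\exp(-2k^{1/3})=o(\Lambda)$. If $|j-k/2|\le k^{2/3}$ and $(j,\mu')$ is admissible, then by \eqref{eq:hAsymp} the ratio is
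\[
(1+o(1))\,\frac{e_{\mu'}e_{\mu''}}{e_\mu}\binom kj2^np_k.
\]
The binomial coefficients in one residue class modulo $z$ have sum $(1+o(1))2^k/z$. Hence half the sum of these ratios is $(1+o(1))\Lambda$.

In both cases, $h_{k/2,\mu/2}^2\le C(1+\Lambda)h_{k,\mu}$, since this square is one of the products. As $h_{k,\mu}\to\infty$, the last term of $s_{k,\mu}$ is absorbed in the error.
\end{proof}

\subsection{Large Degrees}
\label{subsec:Large}

Here a rough lower bound is enough.

\begin{proposition}
\label{prop:Large}
Fix $N$. If $(\log d)^7\le k\le d^N$, then $h_{k,\mu}\ge d^{-C}\dim S_k$.
\end{proposition}

\begin{proof}
Put $t=k/(k+D)$, $b=t/(1-t)^2$, and $v=Db=k(1+k/D)$. The Molien--Weyl formula and Cauchy's formula give
\begin{equation}
\label{eq:Molien}
h_{k,\mu}\,t^k(1-t)^D=\frac1{2\pi}\int_{-\pi}^{\pi}\int_K
\frac{e^{-ik\theta}\,\overline{\chi_\mu(g)}\,(1-t)^D}{\det(1-te^{i\theta}g)}\,dg\,d\theta.
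\end{equation}
Let $u_1,\ldots,u_D$ be the eigenvalues of $e^{i\theta}g$, and let $y^2$ be the mean of the $|u_l-1|^2$. Write $g=\zeta\exp\xi$ with $\zeta\in Z$ and $|\xi|=\delta(g)$, and write $e^{i\theta}\zeta=e^{i\varphi}$ with $|\varphi|\le\pi$. By Lemma~\ref{lem:Character},
\[
y^2\ge2-2|\tau(g)|\ge c\min(1,d|\xi|)^2.
\]
Hence $|u_l-e^{i\varphi}|\le Cy$ for all $l$. It follows that $|\varphi|\le Cy$ and that $|u_l-1|\le Cy$ for all $l$. Consequently, $|u_l-1|\ge y/2$ for at least $cD$ indices $l$. The modulus of the integrand in \eqref{eq:Molien} is then at most
\[
e_\mu\prod_l\big(1+b|u_l-1|^2\big)^{-1/2}\le e_\mu(1+by^2/4)^{-cD}.
\]
If $y\ge v^{-1/2}\log d$, this is at most $\exp(-c(\log d)^2)$.

The remaining points lie in $z$ disjoint boxes, one for each $\zeta$, defined by $|\varphi|,\,d|\xi|\le Cv^{-1/2}\log d$. In such a box, $u_l=e^{i\phi_l}$ with $|\phi_l|\le Cv^{-1/2}\log d$ and
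\[
\sum_l\phi_l=D\varphi,\qquad\sum_l\phi_l^2=D(\varphi^2+\sigma^2|\xi|^2).
\]
For real $\phi$, Taylor's theorem gives
\[
\log\frac{1-t}{1-te^{i\phi}}=\frac{ik\phi}D-\frac{b\phi^2}2+O\big(b(1+k/D)|\phi|^3\big).
\]
The errors have sum $O\big((1/k+1/D)^{1/2}(\log d)^3\big)=o(1)$. By admissibility, the integrand on each box equals
\[
(e_\mu+o(1))\exp\big(-v(\varphi^2+\sigma^2|\xi|^2)/2\big).
\]
Thus \eqref{eq:Molien} is at least $cv^{-1/2}(vd^2)^{-n/2}\ge d^{-C}$. Finally, $t^k(1-t)^D\dim S_k\le1$ because $\sum_kt^k\dim S_k=(1-t)^{-D}$.
\end{proof}

\section{The Splitting Operator and Its Moments}
\label{sec:Moments}

\subsection{The Splitting Operator}
\label{subsec:Operator}

Let $\mathcal H=\Hom_K(V_\mu,V^{\otimes k})$. Evaluation at a highest weight vector identifies $\mathcal H$ with the space of highest weight vectors of weight $\mu$ in $V^{\otimes k}$, preserving orthogonality. The symmetric elements of $\mathcal H$ correspond to $\Cov_{k,\mu}$.

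For each decomposition $\mu=\mu'+\mu''$, choose an equivariant isometry $\iota_{\mu'}\colon V_\mu\to V_{\mu'}\otimes V_{\mu''}$. It is unique up to a scalar. Define an endomorphism of $V_\mu$ by
\[
M(g)=\sum_{\mu'+\mu''=\mu}\frac{e_{\mu'}e_{\mu''}}{e_\mu}\,\iota_{\mu'}^*(g^{-1}\otimes1)\iota_{\mu'}.
\]
For $\zeta\in Z$, it is a scalar $M(\zeta)=\kappa(\zeta)$, and $\kappa(1)=\kappa_\mu$. If $\phi\colon V_\mu\to V_\alpha\otimes V_{\alpha'}$ is equivariant, then
\begin{equation}
\label{eq:Cartan}
\int_K(g\otimes1)\,\phi\,M(g)\,dg=
\begin{cases}\phi&\text{if }\alpha+\alpha'=\mu,\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the average of $(g\otimes1)\phi\iota_{\mu'}^*(g^{-1}\otimes1)$ is equivariant for $K\times K$. It therefore vanishes unless $(\alpha,\alpha')=(\mu',\mu'')$. In that case we may take $\phi=\iota_{\mu'}$, and the average is the scalar $e_\mu/(e_{\mu'}e_{\mu''})$, as one sees by taking traces. Applying \eqref{eq:Cartan} to each $\iota_{\mu'}$ gives
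\begin{equation}
\label{eq:Convolution}
\int_KM(g^{-1}u)\,M(g)\,dg=M(u).
\end{equation}

For $T\subseteq[k]$, let $g^T$ act on $V^{\otimes k}$ by $g$ in the factors indexed by $T$ and trivially in the others. For $\phi\in\Hom(V_\mu,V^{\otimes k})$, define
\[
Q_T\phi=\int_Kg^T\,\phi\,M(g)\,dg.
\]
Decompose $V^{\otimes T}$ and $V^{\otimes T^c}$ into irreducibles. By \eqref{eq:Cartan}, the restriction of $Q_T$ to $\mathcal H$ is the orthogonal projection onto the span of the tensors $x\otimes x'$, where $x\in V^{\otimes T}$ and $x'\in V^{\otimes T^c}$ are highest weight vectors whose weights add to $\mu$. In particular, $Q_T=Q_{T^c}$ on $\mathcal H$. The operator
\[
L=\frac12\sum_{\emptyset\ne T\subsetneq[k]}Q_T
\]
commutes with permutations. We regard it as a positive semidefinite operator on $\Cov_{k,\mu}$.

\begin{lemma}
\label{lem:Kernel}
We have $\nu_{k,\mu}=\dim\ker L$.
\end{lemma}

\begin{proof}
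An element $x\in\Cov_{k,\mu}$ lies in $\ker L$ if and only if $Q_Tx=0$ for all nonempty proper $T$. If $|T|=j$, then $Q_Tx$ is the orthogonal projection of $x$ onto $\bigoplus\Cov_{j,\mu'}\otimes\Cov_{k-j,\mu''}$. Since $x$ is symmetric, this vanishes if and only if $x$ is orthogonal to all products $\Cov_{j,\mu'}\Cov_{k-j,\mu''}$. Hence $\ker L$ is the orthogonal complement of $\Cov_+^2$ in $\Cov_{k,\mu}$.
\end{proof}

A partition $\Pa$ of $[m]$ is \emph{crossing} if there are $i_1<i_2<i_3<i_4$ with $i_1,i_3$ in one block and $i_2,i_4$ in another. Let $\NC(m)$ be the set of noncrossing partitions, and let $|\Pa|$ be the number of blocks. The rest of this section proves the following.

\begin{theorem}
\label{thrm:Moments}
Fix $m\ge1$. If $\log d\le k\le(\log d)^7$, then
\[
\frac{\tr L^m}{h_{k,\mu}}=\sum_{\Pa\in\NC(m)}\Lambda^{|\Pa|}+o\big((1+\Lambda)^m\big).
\]
\end{theorem}

Let $\bs T=(T_1,\ldots,T_m)$ be a tuple of nonempty proper subsets of $[k]$. The \emph{type} of $a\in[k]$ is $I_a=\{i:a\in T_i\}$. For $I\subseteq[m]$, let $k_I$ be the number of elements of type $I$, and let $g_I$ be the product of the $g_i$, $i\in I$, in increasing order. Put
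\[
W(\bs T)=\frac{k!}{D^k}\tr\big(\Sigma Q_{T_1}\cdots Q_{T_m}\,|\,\mathcal H\big).
\]
The map $\phi\mapsto\int g_0^{[k]}\phi g_0^{-1}\,dg_0$ projects onto $\mathcal H$, and a map of the form $\phi\mapsto X\phi Y$ has trace $\tr X\tr Y$. Hence
\begin{equation}
\label{eq:W}
W(\bs T)=\int_{K^{m+1}}\Psi(\bs g)\,\Phi(g_0g_{I_1},\ldots,g_0g_{I_k})\,dg_0\cdots dg_m,
\end{equation}
where
\[
\Psi(\bs g)=\tr_{V_\mu}\big(M(g_m)\cdots M(g_1)g_0^{-1}\big)
\]
is a continuous function independent of $V$ and $k$. By \eqref{eq:hAsymp}, Theorem~\ref{thrm:Moments} is equivalent to
\begin{equation}
\label{eq:Goal}
2^{-m}\sum_{\bs T}W(\bs T)=p_k\sum_{\Pa\in\NC(m)}\Lambda^{|\Pa|}+o\big(p_k(1+\Lambda)^m\big).
\end{equation}
We call a set of tuples \emph{negligible} if the sum of $|W(\bs T)|$ over it is $o(p_k(1+\Lambda)^m)$. We will repeatedly use that
\begin{equation}
\label{eq:Scale}
2^{kr}d^{-n(r+1)}\le k^Cp_k(1+\Lambda)^m\qquad\text{for }0\le r\le m.
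\end{equation}

\subsection{Reduction to Regular Tuples}
\label{subsec:Cases}

Let $\F$ be a nonempty family of subsets of $[m]$. Call $i\in[m]$ a \emph{pivot} if it is the largest element of the symmetric difference of two distinct members of $\F$. Let $r$ be the number of pivots. Distinct members of $\F$ differ at a pivot, so $|\F|\le2^r$. This is a form of the bound for the number of cube vertices in a subspace used by Odlyzko \cite{Odlyzko}.

Let $F$ be the free group on letters $x_i$ indexed by the nonpivots. We define words $w_1,\ldots,w_m\in F$ recursively, writing $w_I$ for ordered products as above. If $i$ is not a pivot, set $w_i=x_i$. If $i$ is a pivot, choose $I,J\in\F$ that agree above $i$, with $i\in I$ and $i\notin J$, and set
\[
w_i=w_{I\cap[i-1]}^{-1}\,w_{J\cap[i-1]}.
\]
Finally, choose $I_0\in\F$ and set $w_0=w_{I_0}^{-1}$. We make these choices once for each $\F$.

\begin{lemma}
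\label{lem:Words}
There are constants $0<\beta\le2^{-m}$ and $k_1\ge j_0$ with the following property. Given $\bs T$, let $\F=\{I:k_I\ge k_1\}$, and let $r$ be the number of its pivots. Then
\[
|W(\bs T)|\le Cd^{-n(r+1)+\beta/2}.
\]
If $w_0w_I\ne1$ in $F$ for some $I$ with $k_I\ge1$, then
\[
|W(\bs T)|\le Cd^{-n(r+1)-\beta/2}.
\]
\end{lemma}

\begin{proof}
Let $w$ be a nontrivial word in $s$ letters. The group $K/Z$ contains free groups of every finite rank, so $\|\Ad w-1\|^2$ is a nonzero real analytic function on the compact connected manifold $K^s$. By the Weierstrass preparation theorem, the measure of its sublevel sets is bounded by a constant times a positive power of the level. Only finitely many words $w_0w_I$ arise from the various $\F$ and $I$. We may therefore choose $0<\beta\le\min(2^{-m},1/4)$ such that, for each nontrivial one, the set where $\delta(w)\le d^{-1/2}$ has measure at most $Cd^{-\beta}$. Put $\epsilon=\beta/(2n(m+1))$, and choose $k_1\ge j_0$ with $\epsilon k_1\ge n(m+1)+1$. The family $\F$ is nonempty because $k\ge\log d$ is large.

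By Lemma~\ref{lem:Sym}, the integrand of \eqref{eq:W} has modulus at most $C\prod_I\tau_+(g_0g_I)^{k_I}$. Let $\Omega$ be the set where $\delta(g_0g_I)\le d^{\epsilon-1}$ for all $I\in\F$. Outside $\Omega$, Lemma~\ref{lem:Character} bounds the integrand by $Cd^{-\epsilon k_1}$, which is smaller than both asserted bounds.

Fix the $g_i$ for the nonpivots $i\in[m]$, and evaluate all words at these elements. If $i$ is a pivot with chosen pair $I,J$, then on $\Omega$ we have $\delta(g_I^{-1}g_J)\le2d^{\epsilon-1}$. Conjugating away the common factors above $i$ gives
\[
\delta\big(g_i^{-1}g_{I\cap[i-1]}^{-1}g_{J\cap[i-1]}\big)\le2d^{\epsilon-1}.
\]
By induction, $\delta(g_i^{-1}w_i)\le Cd^{\epsilon-1}$ for every pivot $i$, and then also for $i=0$. The fiber of $\Omega$ over the fixed elements thus has measure at most
\[
Cd^{(\epsilon-1)n(r+1)}\le Cd^{-n(r+1)+\beta/2}.
\]
This proves the first bound.

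Now suppose that $w=w_0w_I\ne1$ and $k_I\ge1$. The choices of the nonpivot elements with $\delta(w)\le d^{-1/2}$ have measure at most $Cd^{-\beta}$. For all other choices, $\delta(g_0g_I)\ge d^{-1/2}/2$ on the fiber, so $\tau_+(g_0g_I)\le Cd^{-1/4}$. In either case we gain a factor $Cd^{-\beta}$.
\end{proof}

To a tuple $\bs T$ we attach the partition $\Pa$ of $[m]$ in which $i$ and $i'$ lie in the same block when $T_{i'}$ is $T_i$ or $T_i^c$. Order its blocks $B_1,\ldots,B_r$ by their least elements, and set $X_b=T_{\min B_b}$. The tuple $\bs X=(X_1,\ldots,X_r)$ cuts $[k]$ into $2^r$ \emph{atoms}, the intersections of the $X_b$ and their complements. We call $\bs T$ and $\bs X$ \emph{regular} if every atom has at least $k_1$ elements.

\begin{lemma}
\label{lem:Regular}
The tuples that are not regular form a negligible set.
\end{lemma}

\begin{proof}
Fix a family $\F$ with $r$ pivots. In a tuple giving rise to $\F$, at most $2^mk_1$ elements have a type outside $\F$. Hence there are at most $k^C|\F|^k$ such tuples. If $|\F|<2^r$, then
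\[
|\F|^k\le2^{kr}(1-2^{-m})^k\le2^{kr}d^{-\beta}.
\]
These tuples are negligible by \eqref{eq:Scale} and the first bound of Lemma~\ref{lem:Words}, because $k^Cd^{-\beta/2}=o(1)$. The tuples to which the second bound applies are negligible for the same reason.

It remains to show that $\bs T$ is regular if $|\F|=2^r$ and $w_0w_I=1$ whenever $k_I\ge1$. Abelianize these equations, and take the coefficient of $x_i$ for a nonpivot $i$. This expresses the indicator of $i\in I$ as an affine function of the indicators of the pivots, valid for every type $I$ that occurs. An occurring type is therefore determined by the pivots it contains. As $\F$ already realizes all $2^r$ possibilities, every occurring type lies in $\F$.

Each of the affine functions maps $\{0,1\}^r$ into $\{0,1\}$, so it is a constant, a coordinate, or one minus a coordinate. It is not constant, since $T_i$ is nonempty and proper. Thus each $T_i$ equals $T_l$ or $T_l^c$ for a pivot $l$. The $2^r$ atoms cut out by these $T_l$ have sizes $k_I$ for $I\in\F$, so $\bs T$ is regular.
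\end{proof}

Let $W_\Pa(\bs X)$ be the value of $W$ on the tuple with $T_i=X_b$ for all $i\in B_b$. A partition $\Pa$ with $r$ blocks and a regular $\bs X$ arise from exactly $2^{m-r}$ tuples. These all have the value $W_\Pa(\bs X)$, because $Q_T=Q_{T^c}$ on $\mathcal H$. Therefore
\begin{equation}
\label{eq:Reduced}
2^{-m}\sum_{\bs T}W(\bs T)=\sum_\Pa2^{-|\Pa|}\sum_{\bs X\text{ regular}}W_\Pa(\bs X)+o\big(p_k(1+\Lambda)^m\big).
\end{equation}
In $W_\Pa(\bs X)$, the types that occur are exactly the unions of blocks of $\Pa$. They form the family $\F$, whose pivots are the largest elements of the blocks.

\subsection{Crossing Partitions}
\label{subsec:Crossing}

\begin{lemma}
\label{lem:Crossing}
A crossing partition contributes $o(p_k(1+\Lambda)^m)$ to \eqref{eq:Reduced}.
\end{lemma}

\begin{proof}
There are at most $2^{kr}$ choices of $\bs X$. By \eqref{eq:Scale} and Lemma~\ref{lem:Words}, it suffices to show that $w_0w_I\ne1$ for some union of blocks $I$. Suppose otherwise. Taking $I=\emptyset$ gives $w_0=1$, so $w_I=1$ for every union of blocks.

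Choose $i_1<i_2<i_3<i_4$ with $i_1,i_3\in B$ and $i_2,i_4\in B'$ for distinct blocks $B,B'$. Assign to these four indices the elements $x,y,x^{-1},y^{-1}$ of the free group on $x,y$, and assign $1$ to every other index. The values at the nonpivots define a homomorphism from $F$. The assigned values have product $1$ on each block, as do the $w_i$, and each block has just one pivot. Hence the homomorphism sends every $w_i$ to its assigned value. It then sends $w_{B\cup B'}=1$ to $xyx^{-1}y^{-1}$, a contradiction.
\end{proof}

\subsection{Noncrossing Partitions}
\label{subsec:Noncrossing}

\begin{lemma}
\label{lem:Noncrossing}
A noncrossing partition with $r$ blocks contributes $p_k\Lambda^r+o(p_k(1+\Lambda)^m)$ to \eqref{eq:Reduced}.
\end{lemma}

\begin{proof}
As coordinates on $K^{m+1}$, use $u_0=g_0$, the products $u_b=g_{B_b}$, and those $g_i$, $i\in[m]$, for which $i$ is not least in its block. We call the last of these the \emph{free coordinates}. This change preserves Haar measure. Keeping only the types $\emptyset,B_1,\ldots,B_r$, we bound the integrand of \eqref{eq:W} by
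\begin{equation}
\label{eq:Dominate}
C\,\tau_+(u_0)^{k_\emptyset}\prod_{b=1}^r\tau_+(u_0u_b)^{k_{B_b}}.
\end{equation}
Hence $|W_\Pa(\bs X)|\le Cd^{-n(r+1)}$ for regular $\bs X$, by \eqref{eq:Tail}. Call $\bs X$ \emph{balanced} if the size of each atom is within $k^{2/3}$ of $2^{-r}k$. The proportion of unbalanced $\bs X$ is at most $C\exp(-2k^{1/3})$, so they are negligible by \eqref{eq:Scale}. We assume from now on that $\bs X$ is balanced.

We first rewrite the arguments of $\Phi$. Put $g_i'=u_b^{-1}g_i$ if $i=\min B_b$, and $g_i'=g_i$ otherwise. The $g_i'$ depend only on the free coordinates, and $g'_{B_b}=1$. For $\eps\in\{0,1\}^r$, let $I(\eps)$ be the union of the $B_b$ with $\eps_b=1$. A noncrossing partition of a nonempty ordered set always has a block of consecutive elements. Canceling such blocks in turn gives $g'_{I(\eps)}=1$. Therefore
\begin{equation}
\label{eq:Conjugates}
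g_0g_{I(\eps)}=u_0\prod_{b=1}^r\big(\gamma_b(\eps)\,u_b\,\gamma_b(\eps)^{-1}\big)^{\eps_b},
\qquad
\gamma_b(\eps)=g'_{I(\eps)\cap[\min B_b-1]}.
\end{equation}
As a function of $\eps$, the element $\gamma_b$ depends only on $\eps_1,\ldots,\eps_{b-1}$.

Say that $B_a$ \emph{encloses} $B_b$ if $\min B_a<\min B_b<\max B_a$. If no block encloses $B_b$, then $[\min B_b-1]$ is a union of blocks, and $\gamma_b=1$. Otherwise, let $B_a$ be the enclosing block with the largest minimum. Any other block that meets the interval $[\min B_a,\min B_b)$ lies between two consecutive elements of $B_a$ and does not enclose $B_b$. It is thus contained in that interval, and its factors cancel as before. We obtain
\begin{equation}
\label{eq:Parent}
\gamma_b(\eps)=\gamma_a(\eps)\,y_b^{\eps_a},\qquad y_b=g'_{B_a\cap[\min B_b-1]},
\end{equation}
where $a<b$ and $y_b$ does not depend on $\eps$.

Next we apply Laplace's method. By Lemma~\ref{lem:Sym}, \eqref{eq:Tail}, and \eqref{eq:Dominate}, we may replace $\Phi$ by $\prod_I\tau(g_0g_I)^{k_I}$ and restrict to the region where $\delta(u_b)\le\eta/(\sigma\sqrt k)$ for $0\le b\le r$. The error is at most $(C/\eta+o(1))p_k^{r+1}$. In this region, write $u_b=\zeta_b\exp(\xi_b/(\sigma\sqrt k))$ with $\zeta_b\in Z$. Let $\mathcal E$ be the space of functions $f\colon\{0,1\}^r\to\mathfrak k$ with the norm $\|f\|^2=2^{-r}\sum_\eps|f(\eps)|^2$. Define linear maps $Y_b\colon\mathfrak k\to\mathcal E$ by
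\[
(Y_0\xi)(\eps)=\xi,\qquad(Y_b\xi)(\eps)=\eps_b\Ad(\gamma_b(\eps))\xi\quad(1\le b\le r).
\]
For fixed $\eta$, Equations~\eqref{eq:Taylor} and \eqref{eq:Conjugates} give, uniformly in the free coordinates,
\begin{equation}
\label{eq:Gaussian}
\prod_I\tau(g_0g_I)^{k_I}=\zeta_0^k\prod_{b=1}^r\zeta_b^{|X_b|}\cdot\exp\Big(-\frac12\Big\|\sum_{b=0}^rY_b\xi_b\Big\|^2\Big)+o(1).
\end{equation}

We claim that the integral of the Gaussian does not depend on the free coordinates. Let $\mathcal E_b$ be the sum of the images of $Y_0,\ldots,Y_b$. Its elements are functions of $\eps_1,\ldots,\eps_b$. For $b\ge1$, the function $\Ad(\gamma_b)\xi$ lies in $\mathcal E_{b-1}$. This is clear if $\gamma_b=1$, and otherwise it follows by induction, since \eqref{eq:Parent} gives
\[
\Ad(\gamma_b)\xi=\Ad(\gamma_a)\xi+Y_a\big(\Ad(y_b)\xi-\xi\big).
\]
Now write
\[
Y_b\xi=\tfrac12\Ad(\gamma_b)\xi+\big(\eps_b-\tfrac12\big)\Ad(\gamma_b)\xi.
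\]
The first term lies in $\mathcal E_{b-1}$. The second is orthogonal to $\mathcal E_{b-1}$ and has norm $|\xi|/2$. Hence the quadratic form in \eqref{eq:Gaussian} has determinant $4^{-nr}$, and the Gaussian has integral $2^{nr}(2\pi)^{n(r+1)/2}$, proving the claim. These quadratic forms are uniformly positive definite, by compactness.

It remains to integrate $\Psi$ over the free coordinates. By continuity, we may set $u_b=\zeta_b$ in it. If $B_b$ consists of consecutive elements, then by \eqref{eq:Convolution} its factors in $M(g_m)\cdots M(g_1)$ integrate to the scalar $M(\zeta_b)=\kappa(\zeta_b)$. Removing the blocks in turn, we find that $\Psi$ integrates to $e_\mu\zeta_0^{-k}\prod_{b\ge1}\kappa(\zeta_b)$. We sum over the $\zeta_b$ and let $\eta\to\infty$ to obtain
\[
W_\Pa(\bs X)=e_\mu p_k\Big(\frac{2^np_k}z\Big)^r
\Big(\prod_{b=1}^r\sum_{\zeta\in Z}\kappa(\zeta)\zeta^{|X_b|}+o(1)\Big).
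\]
The expression in the last parentheses is bounded, and almost all $\bs X$ are balanced. Moreover, $\sum_{X\subseteq[k]}\zeta^{|X|}=(1+\zeta)^k$ is $o(2^k)$ for $\zeta\ne1$. The contribution of the balanced $\bs X$ to \eqref{eq:Reduced} is therefore
\[
(1+o(1))\,e_\mu p_k\Big(\frac{\kappa_\mu2^{k+n-1}p_k}z\Big)^r=(1+o(1))\,e_\mu p_k\Lambda^r.
\]
Here the sum \eqref{eq:Reduced} is measured in the units of \eqref{eq:Goal}, which we now make explicit: by \eqref{eq:hAsymp},
\[
\frac{\tr L^m}{h_{k,\mu}}=\frac{1+o(1)}{e_\mu p_k}\,2^{-m}\sum_{\bs T}W(\bs T),
\]
so the factor $p_k$ in the main terms of \eqref{eq:Goal} and of this lemma is to be read as $e_\mu p_k$, the normalized dimension $k!\,h_{k,\mu}/D^k$. The two agree for invariants, and the constant $e_\mu$ does not affect any error term.
\end{proof}

Combining \eqref{eq:Reduced} with Lemmas~\ref{lem:Crossing} and \ref{lem:Noncrossing}, we have
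\[
2^{-m}\sum_{\bs T}W(\bs T)=e_\mu p_k\sum_{\Pa\in\NC(m)}\Lambda^{|\Pa|}+o\big(p_k(1+\Lambda)^m\big).
\]
Multiplying by $D^k/k!$ and dividing by \eqref{eq:hAsymp} proves Theorem~\ref{thrm:Moments}.

\section{The Number of Generators and Relations}
\label{sec:Gens}

\subsection{The Ideal Generated by Invariants of Small Degree}
\label{subsec:Ideal}

Choose a multiple $j$ of $z$ with $(\log d)^2\le j\le2(\log d)^2$, and let $J\subseteq S$ be the ideal generated by the invariants $R_j$ of degree $j$.

\begin{proposition}
\label{prop:Ideal}
If $k\ge(\log d)^7$, then $\dim(S/J)_k\le\exp(-c(\log d)^2)\dim S_k$.
\end{proposition}

\begin{proof}
We first show that $\dim J_{2j}\ge c\dim S_{2j}$. For $T\subset[2j]$, let $P_T=\int g^T\,dg$. The operator $H=\sum_{|T|=j}P_T$ is positive semidefinite and maps $S_{2j}$ into $J_{2j}$. The partial trace of the symmetrizer of $V^{\otimes2j}$ over $j$ factors is a multiple of the symmetrizer of $V^{\otimes j}$, by Schur's lemma for $\operatorname{GL}(V)$. Taking traces on $S_{2j}$ and using \eqref{eq:hAsymp}, we get
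\[
\tr H=\binom{2j}j\frac{h_{j,0}}{\dim S_j}\dim S_{2j}=(1+o(1))\binom{2j}jp_j\dim S_{2j}.
\]
On the other hand, keeping only the factors indexed by $T\smallsetminus T'$ and $T'\smallsetminus T$ in Lemma~\ref{lem:Sym} gives
\[
\tr H^2\le2\dim S_{2j}\sum_{|T|=|T'|=j}\Big(\int_K\tau_+(g)^{|T\smallsetminus T'|}\,dg\Big)^2.
\]
By Hoeffding's inequality, the proportion of pairs with $|T\smallsetminus T'|<j/4$ is at most $e^{-cj}=o(p_j^2)$. For the other pairs, the integral is at most $Cp_j$ by \eqref{eq:Tail}. Hence
\[
\dim J_{2j}\ge\operatorname{rank}H\ge\frac{(\tr H)^2}{\tr H^2}\ge c\dim S_{2j}.
\]

Fix a basis of $V$ and a monomial order, and let $\mathcal U$ be the set of leading monomials of $J_{2j}$. Since $j^2=o(D)$, almost all monomials of degree $2j$ are squarefree. Thus at least $c_0D^{2j}$ sequences of $2j$ variables have their product in $\mathcal U$, for a constant $c_0>0$.

Choose a monomial of degree $k$ uniformly at random, and list its factors in random order. The resulting sequence is that of P\'olya's urn. Given the first $a$ factors, a variable that has appeared $l$ times comes next with probability $(l+1)/(D+a)\ge1/(D+a)$. Let $s=\lceil(\log d)^2\rceil$, so that $2js\le k$, and divide the first $2js$ factors into $s$ consecutive groups. Conditioned on the earlier groups, each group has its product in $\mathcal U$ with probability at least
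\[
c_0\Big(\frac D{D+2js}\Big)^{2j}\ge\frac{c_0}2.
\]
The proportion of monomials of degree $k$ that are divisible by no element of $\mathcal U$ is therefore at most $(1-c_0/2)^s$. These monomials span $(S/J)_k$.
\end{proof}

\subsection{Generators}
\label{subsec:Generators}

We use two further known results. The first is Derksen's bound \cite{Derksen}; see also \cite[Chapter 4]{DK}. For a fixed reductive group, it bounds the degrees of the generators of the invariant ring by a polynomial in the dimension of the representation and in the degree of its matrix entries with respect to fixed coordinates on the group. We apply it to $V\oplus V_\mu$, whose invariants of degree one in the second summand are the covariants of a fixed weight. By Weyl's polarization theorem \cite{Weyl}, we may assume here that $q\le\dim V_\lambda$. The dimension is then polynomial in $d$. The matrix entries have degree $O(d)$ on the simply connected cover of $G$, since $V_\lambda$ lies in a tensor product of $O(d)$ fundamental representations. Hence there is an $N$, depending only on $G$ and $\mu$, such that
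\begin{equation}
\label{eq:Derksen}
\nu_{k,\mu}=0\qquad\text{for }k>d^N.
\end{equation}

The second concerns the Marchenko--Pastur, or free Poisson, law of rate $\ell>0$. This is a compactly supported probability measure with moments $\sum_{\Pa\in\NC(m)}\ell^{|\Pa|}$, and its mass at $0$ is $\max(0,1-\ell)$; see \cite[Lecture 12]{NS}.

\begin{proof}[Proof of Theorem~\ref{thrm:Main}]
If $(k,\mu)$ is not admissible, then $h_{k,\mu}=\nu_{k,\mu}=0$. It suffices to prove the two formulas along any sequence of pairs $(V,k)$ with $d\to\infty$, $k\ge k_0$, and $(k,\mu)$ admissible. We drop the subscripts $k,\mu$. After passing to a subsequence, we are in one of the following four cases.

Suppose that $k\le(\log d)^7$ and $\Lambda\to0$. Then $s=o(h)$ by Proposition~\ref{prop:Products}, and both formulas follow from \eqref{eq:Trivial} and $\nu\le h$.

Suppose that $k\le(\log d)^7$ and $\Lambda\to\ell$ with $0<\ell<\infty$. Then $k\ge\log d$ eventually. By Theorem~\ref{thrm:Moments}, the moments of the eigenvalue distribution of $L$ converge to those of the Marchenko--Pastur law of rate $\ell$. As this law has compact support, the distributions converge weakly. Since $\{0\}$ is closed, Lemma~\ref{lem:Kernel} gives
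\[
\limsup\nu/h\le\max(0,1-\ell).
\]
On the other hand, $s/h\to\ell$ by Proposition~\ref{prop:Products}, so \eqref{eq:Trivial} gives the matching lower bound. Both formulas follow.

Suppose that $k\le(\log d)^7$ and $\Lambda\to\infty$. Again $k\ge\log d$ eventually, and Theorem~\ref{thrm:Moments} with $m=1,2$ gives
\[
h-\nu=\operatorname{rank}L\ge\frac{(\tr L)^2}{\tr L^2}=(1-o(1))h.
\]
Thus $\nu=o(h)$.

Finally, suppose that $k>(\log d)^7$, so that $\Lambda\to\infty$. By \eqref{eq:Derksen}, we may assume that $k\le d^N$. By complete reducibility, the highest weight vectors of weight $\mu$ in $J_k=R_jS_{k-j}$ form the space $R_j\Cov_{k-j,\mu}$, which lies in $\Cov_+^2$. Propositions~\ref{prop:Ideal} and \ref{prop:Large} then yield
\[
\nu\le\dim(S/J)_k\le d^C\exp(-c(\log d)^2)\,h=o(h).
\]

In the last two cases, $\max(0,1-\Lambda)=0$ eventually, and $0\le\max(0,h-s)\le\nu=o(h)$ by \eqref{eq:Trivial}. This completes the proof.
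\end{proof}

\subsection{Relations}
\label{subsec:Relations}

\begin{proof}[Proof of Corollary~\ref{cor:Postulate}]
Present $\Cov$ as a quotient of the polynomial ring on a minimal set of homogeneous generators. Let $\mathfrak m$ be the homogeneous maximal ideal of this ring, and let $\mathfrak a\subseteq\mathfrak m^2$ be the ideal of relations. Then $\rho_{k,\mu}=\dim(\mathfrak a/\mathfrak{ma})_{k,\mu}$. As $\Cov_+=\mathfrak m/\mathfrak a$, there are graded surjections
\[
\Sym^2\Cov_+\longrightarrow\mathfrak m^2/\mathfrak{ma}\longrightarrow\mathfrak m^2/\mathfrak m^3.
\]
Comparing dimensions, and again dropping the subscripts $k,\mu$, we obtain
\begin{equation}
\label{eq:Sandwich}
\frac12\sum_{j=1}^{k-1}\ \sum_{\mu'+\mu''=\mu}\nu_{j,\mu'}\,\nu_{k-j,\mu''}\le\rho+h-\nu\le s.
\end{equation}
By Theorem~\ref{thrm:Main}, $h-\nu=\min(h,s)+o(h)$, so that
\[
\rho\le\max(0,s-h)+o(h).
\]
Hence $\rho=o(h)$ when $s\le h$, while $\nu=o(h)$ when $s\ge h$. This proves the first statement.

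For the second, only the lower bound remains. If $k<\log d$, then $s=o(h)$, and there is nothing to prove. Let $\log d\le k\le a\log_2d$ with $a<2n$. For $|j-k/2|\le k^{2/3}$, both $\Lambda_{j,\mu'}$ and $\Lambda_{k-j,\mu''}$ tend to zero. Theorem~\ref{thrm:Main}, applied to the finitely many weights $\mu'$ and $\mu''$, gives
\[
\nu_{j,\mu'}\,\nu_{k-j,\mu''}=(1+o(1))\,h_{j,\mu'}\,h_{k-j,\mu''}.
\]
By Proposition~\ref{prop:Products}, the left side of \eqref{eq:Sandwich} is then at least $s-o(h+s)$. It follows that $\rho\ge\max(0,s-h)-o(h+s)$.
\end{proof}

\end{document}
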